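\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=30truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\soc}{\mathrm{soc}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\trd}{\mathrm{trd}}
\newcommand{\hf}{\tfrac12}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title{A closed formula for the Zelevinsky--Aubert duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 11S37, 05E10}
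\keywords{Zelevinsky--Aubert duality; Derivatives; Lattices}

\begin{document}
\maketitle

\begin{abstract}
We prove a closed, non-recursive formula for the Langlands data, signs included, of the Zelevinsky--Aubert dual of any irreducible representation of a quasi-split $p$-adic symplectic, orthogonal or unitary group. It is the analogue of the Knight--Zelevinsky formula for general linear groups. To obtain it, we parametrize Langlands data by lattices over $\C[[z]]$ stable under an involution, and show that the duality is the passage to the dual lattice.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $F$ be a non-Archimedean local field of characteristic zero. Zelevinsky's involution \cite{Z} on the irreducible representations of $\GL_n(F)$ can be described in three ways. M{\oe}glin--Waldspurger \cite{MW} computed it on multisegments by a recursion, and they identified it with a duality between orbits of graded nilpotent operators. Knight--Zelevinsky \cite{KZ} then found a closed formula in terms of families of disjoint paths.

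Aubert \cite{Au} defined the involution $\pi\mapsto\hat\pi$ for every reductive $p$-adic group. For classical groups, after partial results such as \cite{J3}, the first complete description was the algorithm of Atobe--M{\'i}nguez \cite{AM}, which descends by derivatives and climbs back by socles. Lanard--M{\'i}nguez \cite{LM1} later gave a recursion in the style of \cite{MW}; see also \cite{Bo}. These results concern $\Sp_{2n}(F)$ and split $\SO_{2n+1}(F)$. Their validity for the other classical groups is stated as an expectation in \cite{LM2}.

A geometric interpretation is asked for in \cite{LM1}. Hazeltine--Lo \cite{HL} gave one, by the duality of orbits, in the bad parity case. This cannot work in good parity, where the duality breaks up $L$-packets. For unipotent representations, Antor--Okada \cite{AO} relate the duality to a Fourier transform of perverse sheaves. We know of no counterpart of the Knight--Zelevinsky formula.
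\vskip 10pt

Our goal is to give such a formula, together with a geometric interpretation, for all quasi-split symplectic, orthogonal and unitary groups. As in \cite{LM1}, the Langlands data of $\pi$ on a supercuspidal line are recorded by a symmetric multisegment $\dd$ with signs on its centered segments. Let $\hat\dd$ be the one attached to $\hat\pi$. Theorem \ref{formula} says that
\[
\#\{\text{segments of $\hat\dd$ containing $[i,j]$}\}
=\#\{\text{segments of $\dd$ meeting $[i,j]$}\}-c(i,j).
\]
Here $c(i,j)$ is the largest number of segments of $\dd$ covered by $j-i$ disjoint nested chains that start between $i$ and $j$ and admit a certain two-colouring. Each sign of $\hat\dd$ is read off from one colour in an optimal family. The proof has three steps.

\begin{description}
\item[Step 1] We extend the formulas of \cite{AM} for non-self-dual derivatives to unitary and even orthogonal groups (Theorem \ref{der}).
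\item[Step 2] We attach to $\dd$ a generic lattice $\LL\subset\C((z))^M$, stable under an involution that sends $z$ to $-z$. We prove that $\hat\dd$ is attached to the dual lattice $\LL^\vee$ (Theorem \ref{geom}).
\item[Step 3] We compute the invariants of $\LL^\vee$ by expanding determinants. The involution causes cancellations, and the colourable families are the terms that survive.
\end{description}

About tempered representations we use only two properties, (T1) and (T2) below, which come from the endoscopic classification. The proof applies to non-quasi-split groups, and in positive characteristic, whenever a parametrization with these two properties is available. We do not establish them in those cases.

Several ideas are borrowed. Without the involution, our lattices are those of the type $A$ Mirkovi{\'c}--Vilonen cycles \cite{AK,Ka}, on which crystal operators come from root subgroups \cite{BG}. The computation of generic Jordan types by paths goes back to Gansner \cite{Ga}. Step 1 uses the rigidity of perfect bases, as in \cite{BK}. Our signed matrices are modelled on the Robinson--Schensted correspondence for $\mathrm{U}(p,q)$ \cite{Tr}; see \cite{DHXZ} for another link between $\mathrm{U}(p,q)$ and $p$-adic classical groups.
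\vskip 10pt

Section \ref{s:not} fixes notation and Section \ref{s:formula} states the results. Section \ref{s:der} treats derivatives. Lattices are introduced in Section \ref{s:lat} and compared with derivatives in Sections \ref{s:nsd} and \ref{s:sd}. The proofs are completed in Section \ref{s:proof}, and Section \ref{s:ex} contains examples.

\section{Notation and preliminaries}\label{s:not}
\subsection{Representations of classical groups}
Let $(G_n)_{n\ge0}$ be a Witt tower of quasi-split symplectic, odd special orthogonal, full even orthogonal or unitary groups over $F$. Let $E$ be the quadratic extension in the unitary case, and $E=F$ otherwise. A parabolic subgroup is the stabilizer $P$ of a flag of isotropic subspaces, whose length we denote by $r(P)$. We write $\times$ and $\rtimes$ for normalized induction. For a representation $\tau$ of $\GL_d(E)$, let $\tau^\vee$ be its contragredient, twisted by the Galois conjugation if $E\ne F$. Self-dual means $\tau\cong\tau^\vee$. We freely use Tadi{\'c}'s formula, Casselman's criterion and the Langlands classification \cite{T,MT,BJ}.

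For $\rho$ unitary supercuspidal, the \emph{segment} $[b,e]_\rho$ has \emph{beginning} $b$ and \emph{end} $e\ge b$. Its Steinberg representation is
\[
\Delta_\rho[b,e]=\soc(\rho|\cdot|^e\times\dots\times\rho|\cdot|^b),
\]
which is denoted $\Delta_\rho[e,b]$ in \cite{AM}. The segment is \emph{negative}, \emph{centered} or \emph{positive} according to the sign of $b+e$. Every irreducible $\pi$ is the socle $L(\Delta_1,\dots,\Delta_k;\pi_0)$ of a unique standard module $\Delta_1\times\dots\times\Delta_k\rtimes\pi_0$, with the $\Delta_i$ negative and $\pi_0$ tempered. Put $\|\pi\|=\sum_i\deg(\Delta_i)(b_i+e_i)^2$. Then $\pi$ occurs once in its standard module, and the other constituents $\pi'$ satisfy $\|\pi'\|<\|\pi\|$.

\subsection{Derivatives and the duality}\label{ss:der}
For $\rho$ supercuspidal, $D_\rho^{(k)}(\Pi)$ is the coefficient of $\rho^k=\rho\times\dots\times\rho$ in the semisimplified Jacquet module of $\Pi$. Put $D_\rho=D_\rho^{(1)}$, so that $D_\rho^k=k!\,D_\rho^{(k)}$. We use the following consequences of Tadi{\'c}'s formula and Frobenius reciprocity; see \cite[Lemma 3.1.3]{J2} and \cite[\S3]{AM}.
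\begin{enumerate}
\item[(D1)] For a Steinberg representation $\Delta$, we have $D_\rho(\Delta\rtimes\Pi)=\Delta'\rtimes\Pi+\Delta''\rtimes\Pi+\Delta\rtimes D_\rho\Pi$. Here $\Delta'$ is $\Delta$ without its end if this end is $\rho$, and $\Delta''$ is $\Delta$ without its beginning if this beginning is $\rho^\vee$. They are zero otherwise.
\item[(D2)] For irreducible $\pi$, the highest nonzero derivative $D_\rho^{(k)}(\pi)$ is a multiple of an irreducible $\pi'$ with $D_\rho\pi'=0$. We call $k$ its \emph{order}. If $\rho$ is not self-dual, it equals $\pi'$, and every such pair $(k,\pi')$ comes from exactly one $\pi$.
\item[(D3)] If $\pi\hookrightarrow\rho^k\rtimes\Pi$ and $\soc(\Pi)$ is irreducible, then $\soc(\Pi)$ occurs in $D_\rho^{(k)}(\pi)$.
\end{enumerate}
The \emph{Zelevinsky--Aubert dual} of $\pi$ is the irreducible representation
\[
\hat\pi=\pm\sum_P(-1)^{r(P)}[\mathrm{Ind}_P\,\mathrm{Jac}_P\,\pi],
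\]
where $P$ runs over the standard parabolic subgroups. See \cite{Au}, and \cite{J1}, \cite[Appendix B]{AGIKMS} for even orthogonal groups. The duality preserves the supercuspidal support, commutes with induction, and satisfies
\begin{equation}\label{dual}
D_\rho^{(k)}(\pi)\,\widehat{\ }\;=D_{\rho^\vee}^{(k)}(\hat\pi).
\end{equation}

\subsection{Tempered representations}
As in \cite{AM}, we take the endoscopic classification \cite{Ar,Mok} as given. Irreducible tempered representations are written $\pi(\phi,\eta)$. Here $\phi$ is a sum of terms $\rho\boxtimes S_a$, and $\eta$ gives a sign to each isomorphism class of summands of \emph{good parity}, that is, self-dual of the same type as $\phi$. The product of the signs, with multiplicities, is $1$. The discrete series correspond to the multiplicity-free $\phi$ of good parity. By convention, if $\rho\boxtimes S_2$ has good parity, then $\rho\boxtimes S_0$ occurs in $\phi$ with sign $+1$.
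\begin{enumerate}
\item[(T1)] If $\tau$ is tempered with parameter $\phi_1$, then $\tau\rtimes\pi(\phi_0,\eta_0)$ is the direct sum of the $\pi(\phi_1+\phi_0+\phi_1^\vee,\eta)$ with $\eta$ extending $\eta_0$.
\item[(T2)] If $\rho$ is unitary and $D_{\rho|\cdot|^x}\pi(\phi,\eta)\neq0$, then $x\ge0$ and $\rho\boxtimes S_{2x+1}\subset\phi$, with multiplicity at least $2$ if $x=0$ and $\rho$ is self-dual. Suppose that $x>0$ and that $\rho\boxtimes S_{2x+1}$ has good parity and multiplicity $m\geq1$. Then $D^{(m)}_{\rho|\cdot|^x}\pi(\phi,\eta)=0$ if $\rho\boxtimes S_{2x-1}$ occurs with the opposite sign. Otherwise this derivative is obtained by replacing the $m$ copies of $\rho\boxtimes S_{2x+1}$ with $\rho\boxtimes S_{2x-1}$, keeping their sign.
\end{enumerate}
For (T1) see \cite{Ar,Mok}. For (T2) see \cite{X,At} and, for all the groups considered here, \cite[Appendix C]{AGIKMS}.

\subsection{Data}
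Fix $N\in\hf\Z$ with $N\ge1$. The \emph{points} are $-N,-N+1,\dots,N$, and the \emph{gaps} are the elements of $\Gamma=\{-N-\hf,-N+\hf,\dots,N+\hf\}$. We say that we are in the \emph{integral} case if $N\in\Z$.

A \emph{datum} $\dd$ is a multiset of segments $[b,e]$ of points, stable under $[b,e]^\vee=[-e,-b]$, with a sign $\eta([-e,e])$ for each centered segment that occurs. Its \emph{support} is the multiset of the points of its segments, and $|\dd|$ is the size of the support.

To $\pi=L(\Delta_1,\dots,\Delta_k;\pi(\phi,\eta))$ we attach the segments of the $\Delta_i$ and the $\Delta_i^\vee$, and one $[-x,x]_\rho$ for each summand $\rho\boxtimes S_{2x+1}$ of $\phi$. For a line $\ell=\{\rho|\cdot|^x\mid x\in x_0+\Z\}$ and any large enough $N$, we define a datum $\dd_\ell(\pi)$ as follows.
\begin{itemize}
\item $\ell$ is \emph{good}: $\ell=\ell^\vee$, and the $\rho\boxtimes S_{2x+1}$ with $x\in x_0+\Z_{\geq0}$ have good parity. Take the segments on $\ell$, with the signs $\eta$.
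\item $\ell$ is \emph{bad}: $\ell=\ell^\vee$, but $\ell$ is not good. Take the segments on $\ell$, \emph{add one copy of every centered segment}, and put $\eta([-x,x])=(-1)^{\lceil x\rceil}$.
\item $\ell$ is \emph{ugly}: $\ell\neq\ell^\vee$. Number $\ell$ by consecutive integers so that the elements which occur lie in $[1,N]$, and give their duals the opposite numbers. Take the segments on $\ell\cup\ell^\vee$, regarded as one line.
\end{itemize}
The data $\dd_\ell(\pi)$ determine $\pi$. By induction on the rank, (T1) and (T2) show that their supports depend only on the supercuspidal support of $\pi$.

\section{The formula}\label{s:formula}
Let $\dd$ be a datum. Let $\PP$ be the set of its segments, with the copies of each segment numbered. Write $p<q$ if $p\subsetneq q$, or if $p$ and $q$ are copies of one segment and $p$ has the smaller number. Let $p^\vee$ be the copy of the dual segment with the same number as $p$. For centered $p$, put
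\[
\epsilon(p)=\eta(p)\cdot(-1)^{\#\{q\in\PP\ \mid\ q<p,\ q\text{ centered}\}}.
\]
For a gap $g$, put $g^\vee=-g$, and write $g<[b,e]$ if $b-\hf\le g\le e+\hf$.

\begin{defi}\label{col}
Let $i\le j$ be in $\{-N-1,\dots,N+1\}$. An \emph{$(i,j)$-family} consists of disjoint chains $g<p_1<\dots<p_k$ with $k\ge0$ and $p_a\in\PP$, one for each gap $g$ with $i<g<j$. A \emph{link} is a pair of consecutive members of a chain, and the \emph{size} of the family is its number of links. A \emph{colouring} gives a sign to each link so that:
\begin{enumerate}
\item[(C1)] a link arriving at a centered $p\in\PP$ has colour $\epsilon(p)$, a link leaving it has colour $-\epsilon(p)$, and a link leaving the gap $0$ has colour $+1$;
\item[(C2)] if $p\ne p^\vee$ is a segment or a gap, then links arriving at $p$ and at $p^\vee$ have opposite colours, and so do links leaving $p$ and $p^\vee$;
\item[(C3)] if $p^\vee$ is not in the family, then links arriving at $p$ and leaving $p$ have opposite colours.
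\end{enumerate}
Let $c(i,j)$ be the largest size of a coloured $(i,j)$-family.
\end{defi}

\begin{thm}\label{formula}
Let $\pi$ be an irreducible representation of $G_n$, let $\ell$ be any line, and form $c(i,j)$ from $\dd=\dd_\ell(\pi)$.
\begin{enumerate}
\item The multiplicity of $[i,j]$ in $\dd_\ell(\hat\pi)$ is
\[
c(i-1,j)+c(i,j+1)-c(i-1,j+1)-c(i,j).
\]
\item Suppose that $[-j,j]$ occurs in $\dd_\ell(\hat\pi)$. In any coloured $(-j,j+1)$-family of the largest size, a link leaves the gap $j+\hf$. If $\alpha$ is its colour, then the sign of $[-j,j]$ is
\[
(-1)^{c(-j,j+1)-1}\,\alpha.
\]
\end{enumerate}
\end{thm}

Summing (1) gives the form stated in the introduction. Indeed, by Section \ref{ss:chains}, $c(-N-1,j)$ counts the segments with $b\le j$, and $c(i,N+1)$ those with $e\ge i$. On an ugly line, every family starting at positive gaps is colourable, and we recover a form of the formula of \cite{KZ}.

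In Section \ref{s:lat} we define an involution $\dd\mapsto\dd^*$ by dualizing a generic lattice of type $\dd$. Theorem \ref{formula} will be deduced from the following.

\begin{thm}\label{geom}
For every irreducible $\pi$ and every line $\ell$, we have $\dd_\ell(\hat\pi)=\dd_\ell(\pi)^*$.
\end{thm}

The involution $*$ does not depend on the group, and every datum that occurs also occurs for some $\SO_{2n+1}(F)$. This confirms the expectation of \cite{LM2} for quasi-split unitary and even orthogonal groups.

\begin{cor}
The algorithm of \cite{LM1}, applied line by line, computes the duality for all the groups $G_n$.
\end{cor}

\section{Explicit formulas for derivatives}\label{s:der}
\subsection{Strings}\label{ss:strings}
To a gap $g$ we attach the \emph{empty segment} $[g+\hf,g-\hf]$. A \emph{padded datum} is a datum together with $n_g=n_{-g}\ge0$ copies of each empty segment. The empty segment at the gap $0$ is centered, with sign $+1$. Inclusion of segments is defined by inequalities between beginnings and ends. The definitions of $\PP$ and $\epsilon$ extend to padded data, with the empty segments counted.

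Fix a point $x\ne0$ and a padded datum. Write a letter $+$ for each segment with end $x$, and a letter $-$ for each segment with end $x-1$. Arrange them by increasing beginning, with $+$ before $-$ for equal beginnings. The letters with beginning $-x$ or $1-x$ form the \emph{block}
\[
+^{m}\,-^{t}\,+^{t}\,-^{m'},
\]
where $m,t,m'$ are the multiplicities of $[-x,x]$, $[-x,x-1]$, $[1-x,x-1]$. Call the block \emph{twisted} if $mm'>0$ and $\eta([-x,x])\,\eta([1-x,x-1])=(-1)^{t+1}$. Put
\[
(m_0,t_0,m_0')=\begin{cases}(m-1,\,t+1,\,m'-1)&\text{if it is twisted},\\(m,\,t,\,m')&\text{otherwise.}\end{cases}
\]
Put $\kappa=\eta([1-x,x-1])$ if $m'>0$, and $\kappa=(-1)^{t_0}\eta([-x,x])$ if $m>0$. These agree when both are defined.

Replace the block by $+^{m_0}-^{t_0}+^{t_0}-^{m_0'}$. In the resulting word, repeatedly remove adjacent letters $-+$, and call these the \emph{pairs}. Two padded data lie in the same \emph{$x$-string} if:
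\begin{enumerate}
\item[(S1)] they agree, signs included, on the segments with $e\notin\{x-1,x\}$ and $b\notin\{-x,1-x\}$;
\item[(S2)] for each $b\ne-x$, they have the same number of letters with beginning $\le b$, and the same number of pairs among these;
\item[(S3)] they have the same $t_0$, the same $\kappa$, and, if $t_0>0$, the same parity of $m$.
\end{enumerate}
Changing the last unpaired $+$ into $-$, or the first unpaired $-$ into $+$, does not affect the pairs.

\begin{lem}\label{string}
A member of an $x$-string is determined by its number of unpaired $+$.
\end{lem}
\begin{proof}
Remove the $t_0$ inner pairs of the block. The word is then cut into pieces $+^i-^j$ of known lengths. Suppose that the unpaired letters before such a piece are $+^k-^l$. We know $k+l$ and $\min(i,l)$ by (S2). The number of unpaired $+$ after the piece is $k+i-\min(i,l)$. It determines $i-l$, hence $i$, $l$ and $k$. So the word is recovered from right to left. By (S3) we recover whether the block is twisted, and its signs. The rest follows from (S1) and symmetry.
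\end{proof}

Given a datum $\dd$, pad it so that $n_{x-1/2}>n_{x+1/2}$. Let $k_x(\dd)$ be the number of unpaired $+$; none of them is an empty segment. Change all of them into $-$, staying in the string, and erase the empty segments. The result $\partial_x\dd$ does not depend on the padding, and $|\partial_x\dd|=|\dd|-2k_x(\dd)$. By Lemma \ref{string}, \emph{$\dd$ is determined by $\partial_x\dd$ and $k_x(\dd)$}.

Call $\dd$ \emph{reduced} if $k_x(\dd)=0$ for all $x\ne0$. Let $\dd$ be reduced. If it has negative segments, their least end is $0$, since otherwise this end would give an unpaired $+$. In particular $\dd$ has no negative ends. If it has no negative segments, the blocks show that it is empty or one of
\begin{equation}\label{red}
m[0,0]+[-1,1]+\dots+[-y,y],\qquad[-\hf,\hf]+\dots+[-y,y].
\end{equation}
Here $m\geq 1$, the signs alternate, and $\eta([-\hf,\hf])=-1$.

\subsection{The non-self-dual case}
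\begin{thm}\label{der}
Let $x\ne0$ be a point of a line $\ell$. The highest derivative of $\pi$ with respect to the supercuspidal representation at $x$ has order $k_x(\dd_\ell(\pi))$. Its datum on $\ell$ is $\partial_x\dd_\ell(\pi)$, and its other data are those of $\pi$.
\end{thm}

Write $D$ for the first derivative at $x$. We need one computation for tempered representations. For symplectic and odd orthogonal groups it is contained in \cite[Theorem 4.2]{At}; we deduce it from (T1) and (T2).

\begin{lem}\label{two}
Let $\ell$ be good and $x>0$. Let $\pi_0=\pi(\phi_0,\eta_0)$ with $\rho\boxtimes S_{2x+1}\not\subset\phi_0$, and write $\Delta_\rho[-x,x]\rtimes\pi_0=\pi_+\oplus\pi_-$ according to the new sign. Let $\pi'_\alpha$ have parameter $\phi'=\phi_0+\rho\boxtimes(S_{2x-1}+S_{2x+1})$, with signs extending $\eta_0$ and equal to $\alpha$ on both added summands. Put $\pi'_\alpha=0$ if there is no such extension. Then
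\[
D\pi_\alpha=[\Delta_\rho[-x,x-1]\rtimes\pi_0]+\pi'_\alpha-\pi'_{-\alpha}.
\]
\end{lem}
\begin{proof}
Put $\Delta=\Delta_\rho[-x,x-1]$, $\Delta^0=\Delta_\rho[1-x,x-1]$, $I=\Delta\rtimes\pi_0$ and $\Pi=\soc(I)$. We claim that $[I]=\Pi+\pi'_++\pi'_-$. We have $DI=\Delta^0\rtimes\pi_0=D\pi'_++D\pi'_-$ and $D^2I=0$. By (D2), the constituents of $I$ not killed by $D$ are the nonzero $\pi'_\pm$, each occurring once. So we must show that $\Pi$ is the only constituent killed by $D$.

Suppose first that $\pi_0$ is a discrete series. In Tadi{\'c}'s formula for $I$, the general linear part of a term is $\Delta_\rho[i,x]\times\Delta_\rho[j,x-1]\times\tau$. Here $i>-x$, $j\ge-x$, and $\tau$ is irreducible and comes from a Jacquet module of $\pi_0$. Assume that this contains a Steinberg representation $\Delta'$ whose segment $[b,e]$ has $b+e\le0$. Then $\tau$ is generic with multiplicity-free support, so it is an irreducible product of Steinberg representations. These are all positive by Casselman's criterion. Hence the beginning of $\Delta'$ comes neither from $\tau$ nor from the first factor. So $b=j$ and $e\ge x-1$. Consequently:
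\begin{enumerate}
\item[(a)] if $b+e<0$, the term is $\Delta\boxtimes\pi_0$;
\item[(b)] if $\Delta'=\Delta^0$ and $x\geq1$, the term is $\Delta^0\boxtimes(\rho|\cdot|^{-x}\rtimes\pi_0)$.
\end{enumerate}
By (a), all constituents other than $\Pi$ are tempered. Their parameter is $\phi'$, by their support. If $\phi'$ is multiplicity-free, they are square-integrable, so the kernel of $\Delta^\vee\rtimes\pi_0\twoheadrightarrow\Pi$ is semisimple. They therefore embed in $\Delta^\vee\rtimes\pi_0$ and are not killed by $D$. If $\phi'$ is not multiplicity-free, each of them embeds in some $\Delta^0\rtimes\pi''$ with $D\pi''\ne0$, by (T1) and (T2). Since $D(\rho|\cdot|^{-x}\rtimes\pi_0)=\pi_0$, (b) shows that there is at most one of them. It is then the nonzero $\pi'_\pm$.

In general, $\pi_0\subset\tau\rtimes\pi_1$ with $\pi_1$ discrete and $\tau$ tempered. No segment of $\tau$ is linked to that of $\Delta$ or $\Delta^\vee$. So $\tau\rtimes\soc(\Delta\rtimes\pi_1)$ is the image of a map $\Delta^\vee\times\tau\rtimes\pi_1\to\Delta\times\tau\rtimes\pi_1$. It is thus a sum of representations $L(\Delta;\pi_0')$, among which only $\Pi$ can occur in $I$. By the discrete case and (T1), the other constituents of $\tau\times\Delta\rtimes\pi_1$ are tempered with equal signs on $\rho\boxtimes S_{2x\pm1}$. They are not killed by $D$, and the claim follows.

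Finally, $D\pi_++D\pi_-=2[I]$ by (D1), and $\Pi$ occurs in both $D\pi_\pm$ by (D3). Since $D^2\pi_\alpha=2D\pi'_\alpha$ by (T2), we get $D\pi_\alpha=\Pi+2\pi'_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{der}]
We begin with a \emph{model case}. Take $G_n=\SO_{2n+1}$, and suppose that the only contribution to $\pi$ outside $\ell$ is one summand $\rho_0$ of good parity, whose sign makes the total product $1$. Then the theorem is \cite[Proposition 6.1, Theorems 7.1 and 7.4]{AM}, with the following dictionary.
\begin{itemize}
\item The best matching functions are the pairs to the left and to the right of the block.
\item On a good line, $m_0,t_0,m'_0$ are the multiplicities of $\rho\boxtimes S_{2x+1}$, $\rho\boxtimes S_{2x}\boxtimes S_2$, $\rho\boxtimes S_{2x-1}$ in the $A$-parameter $\psi$. The block is twisted when $l=0$, and the rule for $l'$ preserves the parity of $m$.
\item On a bad line, the added segments make the block twisted exactly when $t$ is even. So $m_0$ and $m'_0$ are the numbers denoted $m+\kappa$ and $m'+\kappa$ there. The two cases for $\pi'_A$ are those that keep the multiplicity of $[-x,x]$ odd in our datum.
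\end{itemize}
Every datum occurring on a line of a given kind occurs in a model, with the same exponents.

Now let $G_n$ be arbitrary. In the basis of standard modules, $D$ changes only the datum on $\ell$, with the same coefficients as in the model. Indeed, (T1) gives the matrix of multiplication by a Steinberg representation, so (D1) reduces this assertion to tempered representations. On a bad or ugly line, these are irreducibly induced from representations killed by $D$. On a good line, (T1) reduces us to the case where $\rho\boxtimes S_{2x+1}$ has multiplicity at most $2$. Then (T2) and Lemma \ref{two} apply. In particular $D$ preserves the product of the signs on $\ell$.

Given $\pi$, expand in standard modules the irreducible representation of the model with datum $\dd_\ell(\pi)$. Keep the terms with the same product of signs on $\ell$. Complete each of their data by the data of $\pi$ on the other lines, and let $\tilde\pi$ be the corresponding combination of standard modules of $G_n$. The $\tilde\pi$ form a basis of the Grothendieck group, whose highest derivatives obey the theorem. Choose a total order refining $\|\cdot\|$, which is a sum over the lines. Then the bases $\{\pi\}$ and $\{\tilde\pi\}$ are related by a unitriangular matrix.

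In either basis, $D^{(k)}$ maps the vectors of order $k$ injectively to basis vectors. So $\ker D^{(k+1)}$ is spanned by the vectors of order $\le k$. The set of leading indices of a subspace is the same in both bases, so $\pi$ and $\tilde\pi$ have the same order. The map
\[
D^{(k)}\colon\ker D^{(k+1)}/\ker D^{(k)}\longrightarrow\ker D
\]
has a partial permutation matrix in each basis, and the two differ by unitriangular changes of basis. By uniqueness in the Bruhat decomposition, they are equal.
\end{proof}

\subsection{The self-dual case}
Assume that we are in the integral case. Let $m$ be the multiplicity of $[0,0]$ in $\dd$, and let $r$ be the number of segments $[b,0]$ with $b<0$. We single out three kinds of data.
\begin{itemize}
\item $\dd$ is \emph{exceptional} if it has no negative ends, $r=0$, and $m$ is odd.
\item $\dd$ is \emph{of type I} if it has no negative ends and is not exceptional.
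\item $\dd$ is \emph{of type II} if $r\ge1$, $m$ is even and positive, and its segments with negative end are exactly $m$ copies of $[-1,-1]$.
\end{itemize}
For such $\dd$, define $\partial_0\dd$ by replacing each $[b,0]$ with $b<0$ by $[b,-1]$, and likewise for the duals. If $\dd$ has no negative ends, also remove $2\lfloor m/2\rfloor$ copies of $[0,0]$. All remaining signs are kept.

\begin{lem}\label{der0}
Let $\ell$ be the line of a self-dual $\rho$, and let $\dd=\dd_\ell(\pi)$ be of one of these kinds. Let $\pi'$ be obtained from $\pi$ by replacing $\dd$ with $\partial_0\dd$, and put $2k=|\dd|-|\partial_0\dd|$. Then $\pi'$ occurs in $D_\rho^{(k)}(\pi)$. If $\dd$ has no negative ends, this is the highest derivative.
\end{lem}
\begin{proof}
Write $\pi\hookrightarrow\tau\rtimes\pi_0$ and $\pi'\hookrightarrow\tau'\rtimes\pi'_0$, where $\tau,\tau'$ are the socles of the general linear parts of the standard modules. No segment ending at $-1$ begins before a segment ending at $0$. Hence $\tau\hookrightarrow\rho^r\times\tau'$ by \cite[Theorem 5.11]{LaM}. In type II we conclude by (D3).

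Otherwise, every segment of $\tau$ on $\ell$ contains $0$, so $\tau$ commutes with $\rho$. By (T1), $\pi_0\hookrightarrow\rho^{\lfloor m/2\rfloor}\rtimes\pi_0'$. Thus $\pi\hookrightarrow\rho^k\times\tau'\rtimes\pi'_0$. By (D1) and (T2), $D_\rho$ kills the standard module of $\pi'$. The lemma follows from (D1) and (D3).
\end{proof}

\section{Lattices}\label{s:lat}
\subsection{The datum of a lattice}
Let $\OO=\C[[z]]$, $K=\C((z))$ and $\bar f(z)=f(-z)$. Put
\[
W=\bigoplus_{g\in\Gamma}Kv_g,\qquad\theta\Big(\sum_g f_gv_g\Big)=\sum_g\bar f_gv_{-g}.
\]
The letter $\LL$ always denotes a $\theta$-stable $\OO$-lattice in $W$. Its dual $\LL^\vee$, for the bilinear form making $(v_g)$ orthonormal, is again $\theta$-stable. For $S\subset\Gamma$, let $W_S$ be the span of the $v_g$ with $g\in S$, and $\pr_S$ the projection onto it. Then $(\LL\cap W_S)^\vee=\pr_S\LL^\vee$. Angle brackets denote $\OO$-spans.

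For a lattice $\Lambda$ in a coordinate plane, let $M(\Lambda)$ be the sum of its two projections to the axes, modulo $\Lambda$. This is a cyclic module, of the same length as $M(\Lambda^\vee)$. We call $\Lambda$ \emph{split} if $M(\Lambda)=0$. The \emph{head sign} of a nonzero cyclic module $M$ with an action of $\theta$ is the eigenvalue of $\theta$ on $M/zM$.

Define $n_g$ and $\nu_g$ by $\pr_g\LL=z^{n_g}\OO v_g$ and $\pr_g(\LL\cap W_{\ge g})=z^{\nu_g}\OO v_g$. Put $n_0=0$ in the integral case. For a segment $[b,e]$, put $g=b-\hf$, $g'=e+\hf$ and
\[
\LL_{[b,e]}=\pr_{\{g,g'\}}\big(\LL\cap(W_{\le g}+W_{\ge g'})\big).
\]

\begin{defi}
In the datum $\dd(\LL)$, the multiplicity of $[b,e]$ is the length of $M(\LL_{[b,e]})$. The sign of $[-e,e]$ is the head sign of this module times $(-1)^{n_0+k}$, where $k$ is the number of centered segments of $\dd(\LL)$ strictly contained in $[-e,e]$.
\end{defi}

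Let $T$ be the group of diagonal maps generated by $(v_g,v_{-g})\mapsto(zv_g,-zv_{-g})$ for $g>0$ and, if $0\in\Gamma$, by $v_0\mapsto z^2v_0$ and the scalar $z$. It preserves $\dd(\LL)$ and acts simply transitively on the possible $(n_g)$.

Suppose that $\LL\subset\OO^\Gamma$. We pad $\dd(\LL)$ by $(n_g)$. Let $V=\OO^\Gamma/\LL$, let $u_g\in V$ be the image of $v_g$, and let $V_{\ge g}$, $V_{\le g}$ be the submodules generated by the corresponding $u_h$. By Zassenhaus' lemma,
\begin{equation}\label{zass}
M(\LL_{[b,e]})\cong\frac{V_{\le g}\cap V_{\ge g'}}{V_{<g}\cap V_{\ge g'}+V_{\le g}\cap V_{>g'}},
\end{equation}
compatibly with $\theta$. The right side has length $n_g$ if $g=g'$, and vanishes if $g>g'$. So $\nu_g$ is the number of segments, empty or not, with end $g-\hf$. It follows that the point $y$ has multiplicity $\sum_{g>y}(\nu_g-\nu_{-g})$ in the support, and
\begin{equation}\label{size}
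|\dd(\LL)|=2\sum_g g\,\nu_g.
\end{equation}
These formulas are $T$-invariant, so they hold for all $\LL$. Since $\nu_g(\LL^\vee)=-\nu_{-g}(\LL)$, the data $\dd(\LL)$ and $\dd(\LL^\vee)$ have the same support.

\subsection{Generic lattices}
Start from a padded datum. Let $V$ have basis $(\mathbf e_p)_{p\in\PP}$, and put $\theta\mathbf e_p=\epsilon(p)\mathbf e_{p^\vee}$, where $\epsilon(p)=1$ if $p$ is not centered. A \emph{parameter} $(\xi,u)$ consists of an endomorphism $\xi$ of $V$ and vectors $u_g\in V$, for $g\in\Gamma$, such that
\[
\xi\mathbf e_p\in\sum_{q>p}\C\mathbf e_q,\qquad\xi\theta=-\theta\xi,\qquad u_g\in\sum_{p>g}\C\mathbf e_p,\qquad\theta u_g=u_{-g}.
\]
The parameters form a vector space defined over $\Q$. The only relations between the entries of $\xi$ are
\begin{equation}\label{tie}
\xi_{q^\vee p^\vee}=-\epsilon(p)\epsilon(q)\,\xi_{qp}.
\end{equation}
A parameter is \emph{generic} if its coordinates in a rational basis are algebraically independent. We let $z$ act on $V$ by $\xi$.

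The elements of $\PP$ with end $g-\hf$ form a chain. Call the parameter \emph{nondegenerate} if, for each $g$, the coordinate of $u_g$ at the first element of this chain is nonzero, and so are the entries of $\xi$ between consecutive elements. Generic parameters are nondegenerate, since consecutive copies of a centered segment have opposite $\epsilon$. For a nondegenerate parameter, $V_{\ge g}$ is spanned by the segments with end $\ge g-\hf$. So, by \eqref{zass}, the kernel $\LL$ of the map $\OO^\Gamma\to V$, $v_g\mapsto u_g$, has the given padded datum.

For any $\LL$, put
\[
a(\LL)=\hf\tr(\theta\,|\,\LL/z\LL),\qquad\delta(\LL)=\hf\big(|\dd(\LL)|-\lfloor a(\LL)^2\rfloor\big).
\]
Let $\trd(\LL)$ be the transcendence degree over $\Q$ of the field of definition of $\LL$, viewed as a point of a Grassmannian.

\begin{lem}\label{gen}
We have $\trd(\LL)\le\delta(\LL)$. If $\LL\subset\OO^\Gamma$, equality holds if and only if $\LL$ comes from a generic parameter.
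\end{lem}
\begin{proof}
Using $T$, we may assume that $\LL\subset\OO^\Gamma$. Split the two filtrations of $V$ simultaneously and compatibly with $\theta$. In each summand, lift a basis $w,zw,z^2w,\dots$ of the cyclic module \eqref{zass}, taking for $w$ an eigenvector of $\theta$ in the centered case. The bases of dual summands can be chosen to correspond under $\theta$. This shows that $\LL$ comes from a nondegenerate parameter.

Such a basis is adapted to the two complete flags obtained by refining the filtrations by powers of $z$. So the nondegenerate parameters giving $\LL$ form one orbit of the group $B$ of $\PP$-triangular automorphisms commuting with $\theta$. The action is free because the $u_g$ generate $V$. Hence the largest transcendence degree of such a parameter is $\trd(\LL)+\dim B$. It remains to see that the space of parameters has dimension $\delta(\LL)+\dim B$.

Let $s=\tr(\theta|V)$, and let $f$ be the number of centered elements of $\PP$. Put $\iota=1$ if $0\in\Gamma$, and $\iota=0$ otherwise. On strictly triangular matrices, conjugation by $\theta$ has trace $\hf(s^2-f)$. The diagonal part of $B$ has dimension $\hf(|\PP|+f)$. So the dimension of the space of $\xi$, minus $\dim B$, is $-\hf(s^2+|\PP|)$. The space of $u$ has dimension $\hf(|\dd|+|\PP|+\iota s)$. The sum is $\hf(|\dd|-s^2+\iota s)$. Computing the trace of $\theta$ on $\OO^\Gamma/z\LL$ in two ways gives
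\begin{equation}\label{trace}
\tr(\theta\,|\,\LL/z\LL)=\iota-2s.
\end{equation}
Thus $s^2-\iota s=\lfloor a(\LL)^2\rfloor$, as required.
\end{proof}

We call $\LL$ \emph{generic} if $\trd(\LL)=\delta(\LL)$. This property is preserved by $T$ and by $\LL\mapsto\LL^\vee$. By Lemma \ref{gen}, generic lattices with a given datum exist, and they are conjugate under $T$ and $\mathrm{Aut}(\C)$.

\begin{defi}
Put $\dd^*=\dd(\LL^\vee)$, where $\LL$ is any generic lattice with $\dd(\LL)=\dd$.
\end{defi}

This is an involution preserving the support. We will use the following observation twice.

\begin{lem}\label{move}
Let $\LL$ be generic, and let $h\in\GL(W)$ commute with $\theta$. If $h$ is defined over a field of transcendence degree at most $\hf(|\dd(\LL)|-|\dd(h\LL)|)$, then $h\LL$ is generic.
\end{lem}
\begin{proof}
We have $a(h\LL)=a(\LL)$, so the stated bound is $\delta(\LL)-\delta(h\LL)$. As $\LL=h^{-1}(h\LL)$, we get $\trd(h\LL)\ge\delta(h\LL)$.
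\end{proof}

For a point $x$, put $\Lambda_x(\LL)=\pr_{\{x-1/2,\,x+1/2\}}(\LL\cap W_{\ge x-1/2})$. Then
\begin{equation}\label{lamdual}
\Lambda_{-x}(\LL^\vee)=\theta\big(\Lambda_x(\LL)^\vee\big).
\end{equation}

\section{Lattices and derivatives: the non-self-dual case}\label{s:nsd}
Fix a point $x\ne0$, and put $g=x-\hf$, $g'=x+\hf$. Take a generic parameter for a padded datum. The module $Q=V_{\ge g}/V_{>g'}$ has two generators, and it has a basis formed by the letters of Section \ref{ss:strings}. Let $Q_b$ be the image of $V_{<b}\cap V_{\ge g}$ in $Q$. It is spanned by the letters with beginning $\le b$. The module $Q^0=Q_{1-x}/Q_{-x-1}$ is spanned by the block, and $\theta$ acts on it.

\begin{lem}\label{jordan}
Put $\mu=m_0+t_0+m'_0$.
\begin{enumerate}
\item For $b\ne-x$, we have $Q_b\cong\OO/z^{l-k}\oplus\OO/z^k$, where $l$ is the number of letters with beginning $\le b$ and $k$ is the number of pairs among them. Also $Q^0\cong\OO/z^\mu\oplus\OO/z^{t_0}$.
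\item If $t_0>0$, then $\det(\theta\,|\,Q^0/zQ^0)=(-1)^{m'+1}$.
\item If $m+m'>0$, then $\theta$ acts on $z^{\mu-1}Q^0$ by $(-1)^{\mu-1+\zeta}\kappa$, where $\zeta$ is the number of centered elements of $\PP$ below the block.
\end{enumerate}
\end{lem}
\begin{proof}
(1) These modules have at most two generators, so it suffices to find the order of nilpotency of $\xi$. An entry of a power of $\xi$ is a sum of monomials indexed by chains of letters. Chains are the subwords of the form $+^i-^j$. In a word of length $l$ with $k$ pairs, the longest such subword has length $l-k$.

By \eqref{tie}, cancellation can only affect a chain that passes from a copy $p$ of $[1-x,x-1]$ to a copy $q$ of $[-x,x]$ through $j\ge0$ non-centered letters of the block. Replacing those letters by their duals multiplies the monomial by $(-1)^{j+1}\epsilon(p)\epsilon(q)$, and the contribution vanishes exactly when this sign is $-1$.

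For the chains with $m+t+m'$ letters in the block, the sign is $-1$ exactly when the block is twisted. In that case, omitting the first copy of $[-x,x]$ gives a surviving chain with $\mu$ letters in the block. Chains using only the $+$, or only the $-$, of the block always survive, and the modified block has the same numbers of $+$ and $-$. So the longest surviving chain has the length computed from the modified word.

(2) If $t=0$, the block is twisted, and $Q^0/zQ^0$ is spanned by the first copies of the two centered segments. The product of their $\epsilon$ is $(-1)^{m'+1}$.

Let $t>0$. Write $Q^0$ as a quotient of $\OO^2$ by lifting an eigenbasis of $Q^0/zQ^0$. The letters $+$ span a cyclic submodule $C$, whose quotient is cyclic of length $t+m'$. Moreover $C+\theta C$ has colength $m'$. A lift $y\in\OO^2$ of a generator of $C$ is primitive, so $f=\det(y,\theta y)$ has valuation $m'$. Since $-f=\det(\theta\,|\,Q^0/zQ^0)\,\bar f$, the assertion follows.

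(3) The action is scalar: either $z^{\mu-1}Q^0$ is a line, or $m=m'=1$ and (2) applies. If $m'>0$, the chain of length $\mu$ found in (1) starts at the first copy of $[1-x,x-1]$, whose $\epsilon$ is $(-1)^\zeta\kappa$. If $m'=0$, it ends at the last copy of $[-x,x]$, whose $\epsilon$ is $(-1)^{\mu-1+\zeta}\kappa$.
\end{proof}

\begin{prop}\label{comm}
For every datum $\dd$ and every $x\ne0$, we have $(\partial_x\dd)^*=\partial_{-x}(\dd^*)$ and $k_x(\dd)=k_{-x}(\dd^*)$.
\end{prop}
\begin{proof}
For $f\in K$, let $X$ send $v_{g'}$ to $fv_g$ and the other basis vectors to $0$. Put $h_x(f)=1+X+\theta X\theta$. This map commutes with $\theta$ and preserves $W_{>y}$ for all points $y\ne x$. It acts on $W_{\ge g}/W_{>g'}$ by $1+X$. Its inverse transpose is $h_{-x}(-\bar f)$.

\emph{Claim. If $\LL$ and $\LL'=h_x(f)\LL$ are generic and $\Lambda_x(\LL')$ is split, then $\dd(\LL')=\partial_x\dd(\LL)$.}

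Translating by $T$, we may assume that $\LL\subset\OO^\Gamma$, that $f\in\OO$, and that $n_g$ is as large as we wish compared with $n_{g'}$. Then $h_x(f)$ identifies the quotients $V$ and $V'$, together with $\theta$ and all the $V_{>y}$ for $y\ne x$. So it identifies the modules $Q_b$ for $b\ne-x$, the modules $Q^0$, and the modules \eqref{zass} for the segments in (S1). The parity of $m+m'$ is that of $\dim Q^0$, so the signs in (S1) agree too. By Lemma \ref{jordan}, the two padded data lie in the same $x$-string.

For $\LL'$, we have $Q=\OO^2/\Lambda_x(\LL')\cong\OO/z^{\nu_g}\oplus\OO/z^{\nu_{g'}}$ with $\nu_g\ge\nu_{g'}$. Hence all its $\nu_{g'}$ letters $+$ are paired. This proves the claim.

Now let $\LL$ be generic with datum $\dd$, and let $k$ be the length of $M(\Lambda_x(\LL))$. If $k=0$, take $f=0$. Otherwise we can write
\[
\Lambda_x(\LL)=\langle z^nv_{g'},\ z^{n-k}v_{g'}+z^\nu\gamma v_g\rangle,
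\]
where $\gamma$ is a polynomial of degree $<k$ with $\gamma(0)\ne0$. Take $f=-z^{\nu-n+k}\gamma$ and $\LL'=h_x(f)\LL$. Then $\Lambda_x(\LL')=\langle z^{n-k}v_{g'},z^{\nu+k}v_g\rangle$ is split. By \eqref{size}, $|\dd(\LL')|=|\dd|-2k$, so $\LL'$ is generic by Lemma \ref{move}.

The claim gives $\dd(\LL')=\partial_x\dd$. By \eqref{lamdual}, it also applies to $\LL^\vee$ and $\LL'^\vee$ at $-x$, and gives $\dd(\LL'^\vee)=\partial_{-x}(\dd^*)$. The equality of the orders follows by comparing sizes.
\end{proof}

\section{Lattices and derivatives: the self-dual case}\label{s:sd}
Assume that we are in the integral case. Write $v_\pm=v_{\pm1/2}$, $u_\pm=u_{\pm1/2}$ and $\OO^2=\langle v_+,v_-\rangle$. Let $H$ be the group of $K$-linear automorphisms of $Kv_+\oplus Kv_-$ commuting with $\theta$. It acts on $W$, fixing the other $v_g$, and it is stable under inverse transpose. The lattices
\[
\Lambda=\Lambda_0(\LL)\ \subset\ \Lambda'=\LL_{[0,0]}
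\]
depend $H$-equivariantly on $\LL$, and $\Lambda'$ is $\theta$-stable. Call $\LL$ \emph{normal} if $\Lambda=\langle z^iv_+,z^jv_-\rangle$ with $i\le j$. By \eqref{lamdual}, the dual of a normal lattice is normal.

\begin{lem}\label{normal}
Suppose that $\Lambda'/\Lambda$ is cyclic, and put $J=\Lambda'/(\Lambda+\theta\Lambda)$. Let $h\in H$ be such that $h\LL$ is normal. Then the segments of $\dd(h\LL)$ other than $[0,0]$ are obtained from those of $\dd(\LL)$ by replacing each $[b,0]$ with $[b,-1]$, and likewise for the duals. Their head signs are unchanged. The module $M((h\LL)_{[0,0]})$ has the length of $J$ and the opposite head sign.
\end{lem}
\begin{proof}
If $e\notin\{-1,0\}$ and $b\notin\{0,1\}$, then $h$ does not change $\LL_{[b,e]}$. For $b<0$, consider the segments with end $-1$ or $0$ and beginning $\le b$. Their number is the colength of $\Lambda$ in $\pr_{\{\pm1/2\}}(\LL\cap(W_{<b}+W_{>-1}))$, which is also unchanged.

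So we may assume that $\LL$ itself is normal. Then $J=\Lambda'/z^i\OO^2$ is cyclic and $\theta$-stable, say of length $l$. If $l>0$, both coordinates of a generator have valuation $i-l$. In all cases $\Lambda'\cap Kv_+=\Lambda\cap Kv_+$, which says that there is no $[b,0]$ with $b<0$. Moreover $M(\Lambda')=z^{i-l}\OO^2/\Lambda'$ has length $l$. Its head sign is opposite to that of $J$, because $\theta$ has trace $0$ on $z^{i-l}\OO^2/z^{i-l+1}\OO^2$.
\end{proof}

\begin{lem}\label{zero}
Let $\LL$ be generic with datum $\dd$. If $\dd$ is exceptional, no lattice in $H\LL$ is normal. If $\dd$ is of type I or II, then $H\LL$ contains a generic normal lattice, and every normal lattice in $H\LL$ has datum $\partial_0\dd$.
\end{lem}
\begin{proof}
The group $T$ normalizes $H$ and preserves normality. So we may assume that $\LL$ comes from a generic parameter without padding. Then $Q=\OO^2/\Lambda$ has a basis formed by the segments with end $0$ or $-1$. Its quotient $\OO^2/\Lambda'$ is spanned by the $m$ copies of $[0,0]$. Let $\eta$ be their sign.

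\emph{Exceptional case.} Here $\Lambda=\Lambda'$. As in \eqref{trace}, $\theta$ has trace $-2\eta$ on $\Lambda/z\Lambda$. For a normal lattice with $\Lambda$ stable under $\theta$, this trace is $0$.

\emph{Type I.} The module $Q$ is generated by $u_+$ and has length $n=m+r$. Thus $\Lambda=\langle z^nv_+,y\rangle$ and $\Lambda'=\langle z^mv_+,y\rangle$, where $y=v_--fv_+$ and $f=\sum_{j<n}f_jz^j$. We have $f\bar f\equiv1\bmod z^m$, and $f_0=\eta$ if $m>0$.

The coordinates of $u_-$ at the $r$ non-centered letters are independent of all the other coordinates visible in $Q$. So $f_m,\dots,f_{n-1}$ are algebraically independent over $\Q(f_0,\dots,f_{m-1})$. Put $m_+=2\lceil m/2\rceil$, which is at most $n$. The even series $1-f\bar f$ then has valuation exactly $m_+$, after adding $z^n$ to $f$ if necessary when $m_+=n$. Since
\[
\theta y=(1-f\bar f)v_+-\bar fy,
\]
we get $\Lambda=\langle y,z^{n-m_+}\theta y\rangle$ and $\Lambda+\theta\Lambda=\langle z^{m_+}v_+,y\rangle$. The element $h\in H$ with $hy=v_+$ therefore makes $h\LL$ normal.

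The module $\Lambda'/\Lambda$ is cyclic, and $J$ has length $m_+-m$. If $m$ is odd, $J$ is spanned by $z^mv_+$ and has sign $-\eta$. By Lemma \ref{normal}, every normal lattice in $H\LL$ has datum $\partial_0\dd$. Finally, $f\bar f\equiv1\bmod z^m$ makes the $f_j$ with $j<m$ even algebraic over those with $j$ odd. So $h$ has transcendence degree at most $r+\lfloor m/2\rfloor$, and Lemma \ref{move} applies.

\emph{Type II.} Again $\Lambda'=\langle z^mv_+,y\rangle$ with $y=v_--fv_+$ and $f(0)=\eta$. The $r$ non-centered letters with end $0$ span the submodule of $Q$ generated by $z^mu_+$. Its preimage contains $z^mv_+$ and has colength $m$ in $\Lambda'$, so it is $z^m\OO^2$. Hence $\Lambda=z^m\langle z^rv_+,y'\rangle$, where $y'=v_--f'v_+$ and $f'$ is a polynomial of degree $<r$.

Let $q$ be the least of these $r$ letters, and $p$ the last copy of $[-1,-1]$. Then $f'(0)$ is the ratio of the $q$-coordinates of $\xi^mu_-$ and $\xi^mu_+$. The first involves $\xi_{qp}$ and the second does not. So $f'(0)\ne\pm1$.

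It follows that $y',\theta y'$ is a basis of $\OO^2$ and that $\Lambda=z^m\langle y',z^r\theta y'\rangle$. The element $h\in H$ with $hy'=v_+$ makes $h\LL$ normal. The module $\Lambda'/\Lambda$ is cyclic, because $z^my'=z^my+(f-f')z^mv_+$ is not in $z\Lambda'$. The module $J=\Lambda'/z^m\OO^2$ is generated by $y$; it has length $m$ and head sign $-\eta$. We conclude by Lemmas \ref{normal} and \ref{move}, since $h$ has transcendence degree at most $r$.
\end{proof}

\begin{prop}\label{comm0}
We have $(\partial_0\dd)^*=\partial_0(\dd^*)$ in each of the following cases:
\begin{enumerate}
\item $\dd$ is of type I or II, and $\dd^*$ has no negative ends;
\item $\dd$ is reduced.
\end{enumerate}
If $\dd$ is reduced and exceptional, then $\dd^*=\dd$.
\end{prop}
\begin{proof}
In case (1), take $\LL$ generic with datum $\dd$, and $h\LL$ generic and normal. Then $(h\LL)^\vee$ is a normal lattice in $H\LL^\vee$. By Lemma \ref{zero}, $\dd^*$ is not exceptional, and $\dd((h\LL)^\vee)=\partial_0(\dd^*)$.

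If $\dd$ is reduced, so is $\dd^*$ by Proposition \ref{comm}. By (1) we may assume that $\dd$ is exceptional. By the previous paragraph, $\dd^*$ is then exceptional too. Both have the form \eqref{red} with the same $m$ and $y$. By \eqref{trace}, their invariant $a$ is $-(y+1)\eta([0,0])$. Since $a(\LL^\vee)=a(\LL)$, we get $\dd^*=\dd$. The same applies to $\partial_0\dd$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proof}
\subsection{The involution $*$ and coloured families}\label{ss:chains}
\begin{prop}\label{comb}
For every datum $\dd$, the multiplicities and signs of $\dd^*$ are given by the expressions in Theorem \ref{formula}.
\end{prop}
\begin{proof}
Take a generic parameter without padding, with lattice $\LL$. Let $V(i,j)$ be the submodule of $V$ generated by the $u_g$ with $i<g<j$.

\emph{The dimension of $V(i,j)$ is $c(i,j)$.} The module $V/V(i,j)$ is the cokernel of the matrix $(z-\xi\mid u_g)$ over $\OO$. Its rows are indexed by $\PP$, and its columns by $\PP$ and the gaps between $i$ and $j$. The length of the cokernel is the least valuation of a maximal minor.

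A term of such a minor matches the rows with the chosen columns. Its off-diagonal entries are the links of an $(i,j)$-family, and each uncovered element contributes a diagonal entry $z$. So it suffices to show that the monomial of a family has nonzero coefficient in its minor exactly when the family is colourable. Regard the gap $0$ as centered, with $\epsilon=-1$, and change the signs of the columns $u_g$ for $g<0$. Then \eqref{tie} describes all the relations between off-diagonal entries.

Form a graph on the rows and the chosen columns. Its edges are those of the matching, together with a \emph{mirror edge} between any two distinct dual rows or dual chosen columns. Its components are paths and cycles. Call a component \emph{closed} if its vertex set is stable under $\vee$. The closed components are the cycles and the paths with two centered ends.

Another term of the minor has a proportional monomial exactly when its matching has the same image modulo $\vee$. If an edge is exchanged for its dual, then so are the matching edges joined to it by a mirror edge. Such terms therefore arise by applying $\vee$ on some closed components. Doing this on a component $C$ multiplies the term by
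\[
\chi(C)=(-1)^{\#\text{links}+\#\text{mirror edges}}\prod_{p\text{ centered vertex of }C}\epsilon(p).
\]
If $\vee$ fixes the matching on $C$, there are two possibilities. Either $C$ consists of two dual edges, and $\chi(C)=1$. Or it is one edge between centered vertices, whose entry vanishes exactly when $\chi(C)=-1$. Thus the coefficient is nonzero if and only if $\chi(C)=1$ for every closed $C$.

This holds exactly when the vertices can be given signs so that centered vertices have sign $\epsilon$, links and mirror edges join opposite signs, and diagonal edges join equal signs. Colour each link by the sign of its row. After eliminating the uncovered elements, these conditions become (C1)--(C3).

\emph{Multiplicities.} Put $g=i-\hf$ and $g'=j+\hf$. The lattice $(\LL^\vee)_{[i,j]}$ is dual to $\Lambda=\pr_{\{g,g'\}}(\LL\cap W_{[g,g']})$. This is the lattice of relations between $u_g$ and $u_{g'}$ in $V/V(i,j)$. So $M(\Lambda)$ is the intersection of the two cyclic submodules that they generate. Its length $l$ is the expression in Theorem \ref{formula}(1).

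\emph{Signs.} Let $i=-j$ and $l>0$. Then $\Lambda=z^n\langle z^lv_{g'},v_g-fv_{g'}\rangle$, with $f(0)=\pm1$ and $n+l=c(-j,j+1)-c(-j,j)$. Hence
\[
\Lambda^\vee=z^{-n}\langle z^{-l}(v_{g'}+fv_g),\ v_g\rangle,
\]
and $M(\Lambda^\vee)$ has head sign $(-1)^{n+l-1}f(0)$. The multiplicity of $[-y,y]$ in $\dd^*$ is congruent to $c(-y-1,y+1)-c(-y,y)$ modulo $2$. If $0\in\Gamma$, then $n_0(\LL^\vee)=-c(-\hf,\hf)$. Summing over $y<j$, we find that the sign of $[-j,j]$ in $\dd^*$ is $(-1)^{c(-j,j+1)-1}f(0)$.

It remains to identify $f(0)$. For $\alpha=\pm1$, the vector $u_{g'}+\alpha u_g$ generates a submodule of $V/V(-j,j)$ of length $n+l$ if $\alpha=f(0)$, and of smaller length otherwise. This vector is generic in the $\alpha$-eigenspace of $\theta$ on the span of the elements above $g$ or $g'$. So the first part of the proof applies with it as an extra centered column, with $\epsilon=-\alpha$.

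In a largest coloured $(-j,j+1)$-family, a link leaves $g'$, because $n+l>0$. If its colour is $\alpha$, the family is also a coloured family for the new set of columns. The length above is then at least $n+l$, and so $\alpha=f(0)$.
\end{proof}

\subsection{Proof of Theorems \ref{geom} and \ref{formula}}
By Proposition \ref{comb}, it suffices to prove Theorem \ref{geom}. Fix a finite set of lines containing those that occur, and a value of $N$ for each. We use induction, first on the total multiplicity of the points $0$ in the supports, and then on the rank. On each line write $\dd=\dd_\ell(\pi)$ and $\hat\dd=\dd_\ell(\hat\pi)$. The data $\dd$, $\hat\dd$ and $\dd^*$ have the same support.

\emph{Non-reduced data.} Suppose that $k_x(\dd)>0$ for some line and some $x\ne0$. Apply the induction hypothesis to the highest derivative. By \eqref{dual} and Theorem \ref{der}, this proves the theorem on the other lines. With Proposition \ref{comm}, it also gives
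\[
\partial_{-x}\hat\dd=(\partial_x\dd)^*=\partial_{-x}(\dd^*).
\]
Since the sizes agree, $\hat\dd=\dd^*$.

\emph{Reduced data.} We may now assume that $\dd$ is reduced on every line. Then so are $\hat\dd$ and $\dd^*$. On ugly lines they are empty. On half-integral lines they are determined by their support, by \eqref{red}. If $\partial_0\dd=\dd$ on every remaining line, then $\pi$ is supercuspidal, and $\hat\dd=\dd=\dd^*$ by Proposition \ref{comm0}.

So let $\ell$ be the line of a self-dual $\rho$ with $\partial_0\dd\ne\dd$. Use Lemma \ref{der0}, \eqref{dual}, the induction hypothesis and Proposition \ref{comm0}. They prove the theorem on all the other lines, and they give $\partial_0\hat\dd=\partial_0(\dd^*)$ on $\ell$. If there are two such lines we are done, so assume that $\ell$ is the only one.

Neither $\hat\dd$ nor $\dd^*$ has negative ends. Hence they are equal, except possibly for the sign of $[0,0]$ when its multiplicity $m$ is even and positive. Suppose that these signs differ. For one of the two data, the block at $x=1$ is then not twisted. Let $r$ be their common number of segments $[b,0]$ with $b<0$.

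\emph{The case $r=0$.} By \eqref{red} we have $\dd^*=m[0,0]$, and hence $\dd=m[0,0]$. Then $\pi=\rho^{m/2-1}\rtimes\pi_\pm$, where $\pi_+\oplus\pi_-=\rho\rtimes\sigma$ and $\sigma$ is supercuspidal. The definition of the duality gives $\hat\pi_\pm=\pi_\mp$, so the duality changes the sign. By Proposition \ref{comb}, $*$ multiplies the sign by $(-1)^{m-1}=-1$ as well. This is a contradiction.

\emph{The case $r\ge1$.} Consider the word at $x=1$ of the datum whose block is not twisted. All its letters $+$ are paired, and its $m$ letters $[0,0]$ are unpaired. So the ends equal to $0$ outnumber the ends equal to $1$ by at least $m$. For data without negative ends, this difference depends only on the support. The same therefore holds for $\dd$.

Let $\pi_1$ be the representation whose highest $\rho|\cdot|$-derivative is $\pi$, of order $m$. Its datum $\dd_1$ is obtained from $\dd$ by changing the first $m$ unpaired $-$ into $+$. These are nonempty segments, so $\dd_1$ has no negative ends. By \eqref{dual}, Theorem \ref{der} and Proposition \ref{comm},
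\[
\dd_\ell(\hat\pi_1)=\hat\dd+m([-1,-1]+[1,1]),\qquad\dd_1^*=\dd^*+m([-1,-1]+[1,1]).
\]
Both are of type II. Proposition \ref{comm0}(1), applied to $\dd_1^*$, gives $(\partial_0\dd_1)^*=\partial_0(\dd_1^*)$.

Comparing sizes in Lemma \ref{der0}, we see that the highest $\rho$-derivative of $\pi_1$ has order $r$. It is a multiple of a representation $\pi_1'$ with datum $\partial_0\dd_1$. The induction hypothesis applies to $\pi'_1$, so $\hat\pi'_1$ has datum $\partial_0(\dd_1^*)$. On the other hand, $\hat\pi'_1$ is the only constituent of $D_\rho^{(r)}(\hat\pi_1)$. By Lemma \ref{der0}, its datum is $\partial_0\dd_\ell(\hat\pi_1)$. In type II, $\partial_0$ keeps $[0,0]$ and its sign. So $\hat\dd$ and $\dd^*$ have the same sign at $[0,0]$, a contradiction. This completes the proof. \qed

\section{Some examples}\label{s:ex}
We take $\rho$ trivial and omit it from the notation.

\subsection{Example 1}
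Let $\pi=\pi(3^+,5^-,5^-)$ be the tempered representation of $\Sp_{12}(F)$ with parameter $S_3+S_5+S_5$ and the indicated signs. Then $\PP$ is a chain $p_1<p_2<p_3$ with $\epsilon=(+,+,-)$.

By (C1), no chain contains both $p_1$ and $p_2$, so $c(i,i+1)=2$. By (C2), the chains from $\pm\hf$ cannot both start at $p_1$ or $p_2$, so $c(-1,1)=2$. All other $c(i,j)$ with $j-i\ge2$ equal $3$. For both $j=0$ and $j=1$, the colour $\alpha$ is $+1$. Theorem \ref{formula} gives
\[
\hat\dd=[-2,-2]+[2,2]+[-2,-1]+[1,2]+[-1,-1]+[1,1]+2\,[0,0]^-+[-1,1]^+.
\]
This agrees with \cite[\S9.2]{AM}.

\subsection{Example 2}
Let $\dd$ consist of $[-1,1]^+$ together with $[-3,-1]$, $[-2,0]$, $[-2,-2]$, $[-1,0]$ and their duals. This is the example in the introduction of \cite{LM1}, where $\hat\dd$ is found to contain $[-2,2]^+$. The coloured $(-2,3)$-family
\begin{gather*}
-\tfrac32\xrightarrow{-}[-2,-2]\xrightarrow{+}[-3,-1],\qquad
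-\hf\xrightarrow{+}[-1,0]\xrightarrow{-}[-2,0],\\
\hf\xrightarrow{-}[0,1]\xrightarrow{+}[-1,1],\qquad
\tfrac32\xrightarrow{+}[0,2],\qquad
\tfrac52\xrightarrow{+}[2,2]\xrightarrow{-}[1,3]
\end{gather*}
covers all nine segments, so it has the largest size. The sign of $[-2,2]$ is therefore $(-1)^8\cdot(+1)=+1$.

\end{document}
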